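# The gap to the Moore bound tends to infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k\ge3$ and $g\ge7$. We prove that a graph of minimum degree $k$ and girth $g$ either attains the Moore bound or exceeds it by at least $c(g\log k)^c$ vertices, where $c>0$ is absolute. We prove the corresponding result for the degree/diameter problem in every diameter at least three. Thus each positive excess or defect occurs for only finitely many graphs in these ranges.

## 1. Introduction

Put $q=k-1$. The Moore bound is
$$M(k,2m+1)=1+k(1+q+\dots+q^{m-1}),\qquad M(k,2m+2)=2(1+q+\dots+q^m).$$
A graph of minimum degree $k$ and girth $g$ has at least $M(k,g)$ vertices, and the difference is its *excess*. A graph of maximum degree $k$ and diameter $D$ has at most $M(k,2D+1)$ vertices, or at most $M(k,2D)$ if it is bipartite. The difference is its *defect*.

**Previous results.** For $k\ge3$ and $g\ge7$, the bound is attained only by generalized polygons with $g\in\{8,12\}$ (Feit–Higman [9], Bannai–Ito [2], Damerell [7]). Bollobás [6, p. 163] asked whether the least excess is bounded by a constant. Bermond and Bollobás [4] asked the same question for the defect.

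For decades the general bounds improved only by small constants. Excess one is impossible for odd girth [3], and excess two is impossible for even girth at least eight [5]. Further small values are treated in [10, 11, 14, 17]. Unbounded gaps were known for vertex-transitive graphs (see [8]) and conditionally [12].

Garbe [13] recently answered both questions by letting the degree grow. He obtained excess $\Omega(k)$ for $g=7$ and $\Omega(k^{3/5})$ for $g=11$, and defect $\Omega(k^{1/2})$ for $D=3$ and $\Omega(k^{3/10})$ for $D=5$. To our knowledge, the gap was not known to tend to infinity for any other girth or diameter, or for any fixed degree. In particular, the problem was open for cubic graphs.

**Theorem.** *There is an absolute constant $c>0$ with the following property. Let $k\ge3$, $g\ge7$ and $e\ge1$. Suppose that a graph $\Gamma$ on $n$ vertices satisfies one of the following.*

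* *(a) It has minimum degree at least $k$ and girth at least $g$, and $n=M(k,g)+e$.*
* *(b) It has maximum degree at most $k$ and diameter at most $D$, where $g=2D+1$, and $n=M(k,g)-e$.*
* *(c) It is bipartite, with maximum degree at most $k$ and diameter at most $D$, where $g=2D$, and $n=M(k,g)-e$.*

*Then $e\ge c\,(g\log k)^c$.*

Together with the classification of the equality cases, this has the following consequences.

1. For every fixed $k\ge3$, the excess of the $(k,g)$-cages is at least $cg^c$ for all $g>12$. The least defect is at least $cD^c$ for all $D\ge3$.
2. For every fixed $g\ge7$ other than $8$ and $12$, and every fixed $D\ge3$, the gap tends to infinity with $k$. For $g=8,12$ this holds along the degrees for which the Moore bound is not attained.
3. For each $e\ge1$, only finitely many graphs satisfy (a), (b) or (c), over all $k\ge 3$ and $g\ge 7$ together. In particular, the conjectures of [10] on defect two and of [11] on bipartite defect four have at most finitely many exceptions.

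Garbe's bounds remain stronger in his four cases. We do not compute $c$, and we do not treat $g\le6$.

**Method.** The key idea comes from the proof of the Bannai–Ito conjecture by Bang, Dubickas, Koolen and Moulton [1]. Conjugate eigenvalues have equal multiplicities. If multiplicities follow a nonconstant Christoffel function, conjugates are confined to short intervals, and this contradicts the integrality of discriminants.

Our graphs need not be distance-regular, and Christoffel numbers give only the total multiplicity of a *cluster* of eigenvalues. Such clusters also appear in [13]. To reach individual eigenvalues, we prove that a sparse nonnegative integer matrix commuting with the adjacency matrix is rigid (Section 5). This yields a second conjugation-invariant multiplicity function, which gives every cluster the same mass. Using an argument of Lück [16], we show that the *ratio* of the two multiplicities follows the Christoffel function (Section 6). The idea of [1] then applies to this ratio.

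## 2. Setup

Write $g=2m+2-\varepsilon$ with $\varepsilon\in\{0,1\}$, so that $m\ge3$. Put $L=m\log q$, which is within a constant factor of $g\log k$.

Suppose the theorem is false. Then there is a sequence of examples with
$$L\to\infty,\qquad 1\le e=L^{o(1)}.$$
Pass to a subsequence on which the case and $\varepsilon$ are fixed, and each of $m,q$ is constant or tends to infinity. All assertions concern sufficiently late terms of this sequence. From now on, $c$ and $C$ denote positive constants that may change from line to line.

A quantity is **small** if it is $O(L^{-c})$, and **negligible** if it is $O(\exp(-c\sqrt L))$. Small quantities stay small when multiplied by $L^{o(1)}$. Negligible quantities stay negligible when multiplied by $\exp(o(\sqrt L))$, in particular by $m^{O(1)}$.

Define polynomials by
$$U_{-2}=U_{-1}=0,\quad U_0=1,\quad U_{j+1}=xU_j-qU_{j-1}\ \ (j\ge0),$$
$$G_j=U_j-U_{j-2},\qquad F=U_m+\varepsilon U_{m-1}.$$
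Thus $F=G_m+G_{m-1}+\dots+G_0$ if $\varepsilon=1$, and $F=G_m+G_{m-2}+\cdots$ if $\varepsilon=0$.

Let $A$ be the adjacency matrix of $\Gamma$, let $d$ be its distance function, and let $\tau=\frac1n\operatorname{tr}$. In a $k$-regular graph, $G_j(A)$ counts non-backtracking walks of length $j$. Its row sums are $k_j=G_j(k)$, where $k_0=1$ and $k_j=kq^{j-1}$ for $j\ge1$.

**Lemma 1.** *The graph $\Gamma$ is connected and $k$-regular, with girth at least $m+2$. There is a symmetric nonnegative integer matrix $E$ that commutes with $A$ and has the following properties.*

1. *Its row sums all equal an integer $K$ with $1\le K\le e$. The entries of $F(A)$ are at most $K+1$.*
2. *For one of the polynomials $\lambda=\pm F$, the matrix $E$ acts as $\lambda(\theta)$ on the $\theta$-eigenspace of $A$ whenever $\theta\ne\pm k$.*
3. *Its diagonal is zero. If $m\to\infty$, then $E_{uv}=0$ whenever $d(u,v)\le m/2$.*

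*Proof.* Suppose a vertex has degree different from $k$. Perform the Moore count from that vertex if $\varepsilon=1$, or from an incident edge if $\varepsilon=0$. This gives $e\ge q^{m-1}\ge\exp(L/2)$, a contradiction. Connectedness in (a) follows from $n<2M(k,g)$.

We next show that $\Gamma$ is bipartite in case (a) with $\varepsilon=0$. For an edge $f$, let $B_f$ be the set of the $M(k,g)$ vertices within distance $m$ of an end of $f$. This set induces a bipartite graph, since any edge in it outside the Moore tree joins leaves on opposite sides of $f$. So every odd cycle contains a vertex outside $B_f$.

Each vertex lies in $B_f$ for $k(1+q+\dots+q^m)=kM(k,g)/2$ edges $f$, and hence lies outside $B_f$ for $ke/2$ edges. Every odd cycle therefore has length at least $n/e$. But the diameter is $O(m+e)$, so a shortest odd cycle would have length $O(m+e)<n/e$. Hence $\Gamma$ is bipartite.

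Let $J$ be the all-ones matrix if $\varepsilon=1$. If $\varepsilon=0$, let $J$ be the indicator matrix of $d(u,v)\equiv m\pmod2$. It commutes with $A$ and kills the eigenspaces with $\theta\ne\pm k$. Put $E=J-F(A)$ in case (a), and $E=F(A)-J$ otherwise. Counting walks shows that $E\ge0$, with row sums $e$ or $e/2$. This proves 1 and 2. The remaining assertions are immediate in case (a).

In cases (b) and (c), suppose there is a cycle of length $s$ with $h=\lceil s/2\rceil<m$. Split it into two walks from $u$ to $v$ of lengths $\lfloor s/2\rfloor$ and $h$. Extend both by the same non-backtracking walk of length $m-h$, starting along an edge outside the cycle. This gives at least $q^{m-h}/2$ disjoint pairs of walks, counted in row $u$ of $F(A)$, with the two walks in each pair having the same endpoint. Hence
$$m-h\le\log_q(2K)=o(m).$$
So the girth is at least $2m-1\ge m+2$ if $m$ is constant, and at least $(2-o(1))m$ otherwise. Finally, if $E_{uv}>0$, there are two non-backtracking walks of length at most $m$ from $u$ to $v$. The girth is then at most $m+d(u,v)$, which proves 3. ∎

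Let $\Theta$ be the set of eigenvalues of $A$ other than $\pm k$. For $\theta\in\Theta$, let $a(\theta)$ be its multiplicity divided by $n$, and put $a=0$ elsewhere. Note that $|F|\le K$ on $\Theta$.

A set of algebraic numbers, or a function on such a set, is **invariant** if it is invariant under conjugation over $\mathbb Q$. Both $\Theta$ and $a$ are invariant.

## 3. Clusters of eigenvalues

Let $I=[-2\sqrt q,2\sqrt q]$. We use the following standard facts.

* The polynomials $V_j=q^{-j/2}U_j$ satisfy $V_j(2\sqrt q\cos\varphi)=\sin((j+1)\varphi)/\sin\varphi$. They are orthonormal for the semicircle probability measure on $I$.
* The Kesten–McKay measure $\kappa$ is $kq/(k^2-x^2)$ times the semicircle measure. The $G_j$ are orthogonal for $\kappa$, with $\int G_j^2\,d\kappa=k_j$. Also $|G_j|\le k_j$ on $I$.
* If $\deg P$ is less than the girth, every diagonal entry of $P(A)$ equals $\int P\,d\kappa$.
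* Markov's inequality gives $\max_I|P'|\le(\deg P)^2\max_I|P|/(2\sqrt q)$.

Checking the signs of $\sin((m+1)\varphi)+\varepsilon q^{-1/2}\sin(m\varphi)$ shows that the roots of $F$ are
$$t_i=2\sqrt q\cos\varphi_i,\qquad \frac{\pi i}{m+1}\le\varphi_i<\frac{\pi i}{m+1/2}\qquad(1\le i\le m).$$
They are at distance at least $c\sqrt q/m^2$ from one another and from the ends of $I$.

The Christoffel–Darboux formula gives
$$\sum_{j<m}V_j(t_i)V_j(x)=q^{(1-m)/2}\,V_{m-1}(t_i)\frac{F(x)}{x-t_i}.\tag{1}$$
Put $N_i=\sum_{j<m}V_j(t_i)^2$. Since $N_i\ge1+V_{m-1}(t_i)^2\ge|V_{m-1}(t_i)|$, we obtain $|F'(t_i)|\ge q^{(m-1)/2}$.

The identity $1/F(x)=\sum_i1/\big(F'(t_i)(x-t_i)\big)$ now shows that $\Theta$ lies in the union of the **clusters**
$$I_i=[t_i-\Delta,t_i+\Delta],\qquad \Delta=mKq^{(1-m)/2}.$$
As $\Delta$ is negligible, these are disjoint subintervals of $I$. Bounding $F''$ by Markov's inequality gives
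$$|\lambda'|\ge\tfrac12q^{(m-1)/2}\ \text{ on }I_i,\qquad\text{and hence}\qquad\lambda(I_i)\supseteq[-K,K].\tag{2}$$

Let $w_i=\sum_{\theta\in I_i}a(\theta)$, so that $\sum_iw_i=1-o(1)$. Define
$$\Lambda_i(x)=\frac{k^2-x^2}{(k^2-t_i^2)N_i}\sum_{j<m}V_j(t_i)V_j(x).$$
This polynomial has degree $m+1$. It is bounded by $m^{O(1)}$ on $I$, because $k^2-t_i^2\ge k^2/9$. By (1), it equals $1$ at $t_i$ and vanishes at the other roots of $F$ and at $\pm k$. By Markov's inequality, $\Lambda_i(A)$ therefore differs negligibly in norm from the spectral projection for $I_i$. Taking traces, $w_i$ differs negligibly from
$$\omega_i=\int\Lambda_i\,d\kappa=\frac{kq}{(k^2-t_i^2)N_i}.$$

We have $cm\le N_i\le m^3$, since $|V_j|\le j+1$ and $|V_j|+|V_{j+1}|\ge1$ on $I$. Hence
$$c/m^3\le w_i\le C/m.\tag{3}$$
The formula $N_i\sin^2\varphi_i=\sum_{j=1}^m\sin^2(j\varphi_i)$ gives two asymptotic descriptions. If $m$ is constant, then $q\to\infty$ and
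$$w_i\to\frac2{m+1}\sin^2\frac{\pi i}{m+1}.\tag{4}$$
If $m\to\infty$, then, uniformly for $i/m$ in compact subsets of $(0,1)$,
$$mw_i=f(\pi i/m)+o(1),\qquad f(\varphi)=\lim\frac{2kq\sin^2\varphi}{(q-1)^2+4q\sin^2\varphi}.\tag{5}$$
Here $f$ is a continuous, strictly increasing function of $\sin^2\varphi$.

Since $m\ge3$, in both cases the variance of the numbers $mw_i$ is bounded away from zero. Thus
$$\sum_iw_i^2\ge(1+c)/m.\tag{6}$$

We say **almost all $i$** to mean all but $o(m)$ indices. By (3)–(5), it is equivalent to require that the exceptional indices have total $w$-weight $o(1)$. If $m$ is constant, it means all $i$.

## 4. Two arithmetic lemmas

The first lemma is a form of the discriminant argument of [1, Section 5], sharpened by the classical capacity estimate of Schur and Fekete.

**Lemma 2.** *Uniformly over invariant functions $\alpha:\Theta\to[0,\infty)$,*
$$\sum_i\ \sum_{\substack{\theta,\theta'\in \Theta\cap I_i\\ \theta\ne\theta'}}\alpha(\theta)\alpha(\theta')\le\frac{1+o(1)}m\Big(\sum\alpha\Big)^2+O(L^{-1/2})\sum\alpha^2.$$

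*Proof.* Discriminants of minimal polynomials, and resultants of distinct ones, are nonzero integers. Hence
$$\sum_{\theta\ne\theta'}\alpha(\theta)\alpha(\theta')\log|\theta-\theta'|\ge0.$$
Write $\theta=\sqrt q(\zeta+\bar\zeta)$ and $\theta'=\sqrt q(\xi+\bar\xi)$ with $|\zeta|=|\xi|=1$. Then $|\theta-\theta'|=\sqrt q\,|1-\zeta\xi|\,|1-\zeta\bar\xi|$. With $r=1-1/m$, put
$$\begin{aligned}W(\theta,\theta')&=\log(\sqrt q/r)+\log|1-r\zeta\xi|+\log|1-r\zeta\bar\xi|\\&=\log(\sqrt q/r)-2\sum_{j\ge1}\frac{r^j}j\operatorname{Re}(\zeta^j)\operatorname{Re}(\xi^j).\end{aligned}$$
The second expression shows that
$$\sum_{\theta,\theta'}\alpha(\theta)\alpha(\theta')W(\theta,\theta')\le(1+o(1))\frac L{2m}\Big(\sum\alpha\Big)^2.$$
For $|z|=1$ we have $|1-rz|^2=(1-r)^2+r|1-z|^2$. Therefore $W\ge\log|\theta-\theta'|$ and $W\ge\frac12\log q-2\log m$. For distinct points in one cluster, the latter bound gives
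$$\log|\theta-\theta'|\le\log(2\Delta)\le W-L/2+\log(2m^3K).$$
If $\Sigma$ denotes the left side of the lemma, it follows that
$$0\le(1+o(1))\frac L{2m}\Big(\sum\alpha\Big)^2+2\log m\sum\alpha^2-(1-o(1))\frac L2\,\Sigma.$$
Since $m=O(L)$, the lemma follows. ∎

The second lemma is the argument behind Lück's approximation theorem [16]. Fix
$$S=\lfloor L^{1/10}\rfloor,\qquad\rho=S^{-1/2}.$$

**Lemma 3.** *In a finite invariant multiset of algebraic integers of absolute value at most $2K$, only a proportion $o(1)$ of the nonzero members have absolute value at most $3\rho$.*

*Proof.* The product of the nonzero members is a nonzero integer. So the proportion is at most $\log(2K)/\log(1/(3\rho))=o(1)$. ∎

## 5. A polynomial model for $E$

**Proposition 4.** *There is a symmetric $n\times n$ matrix $H(x)$ over $\mathbb Z[x]$, with zero diagonal and entries of degree at most $\delta$, such that:*

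1. *$\|H(x)\|\le K$ for $x\in I$;*
2. *$\delta\le\log_2K$, $\delta S<m$, and $\delta/m$ is small;*
3. *uniformly for $0\le s\le S$ and $0\le j\le m+1$, the following quantity is negligible:*
$$q^{-j/2}\Big(\tau\big(E^sG_j(A)\big)-\int G_j(x)\,\tau\big(H(x)^s\big)\,d\kappa\Big).$$

*Proof.* For $1\le j\le m+1$, one of $G_j,G_{j-1}$ is a summand of $F$, and $G_j(A)\le AG_{j-1}(A)$ entrywise. So the entries of $G_j(A)$ are at most $k(K+1)\le3qK$. For $j\le2$ they are at most $1$. Therefore
$$0\le q^{-j/2}\tau\big(E^sG_j(A)\big)\le3K^{s+1}q^{-j/6}.\tag{7}$$
Also $K^S=\exp(o(\sqrt L))$. If $q\ge\exp(\sqrt L)$, then (7) shows that $H=E$ and $\delta=0$ have the required properties.

Assume from now on that $q<\exp(\sqrt L)$, so that $m>\sqrt L$. Put
$$R=\lceil\log_2(2K^2)\rceil,\qquad\ell=\lfloor\sqrt m\rfloor,\qquad h=\lfloor m/8\rfloor.$$
Then $R^2+RS=o(\ell)$ and $\ell=o(h)$. Non-backtracking walks of length at most $4h$ are the unique geodesics between their ends. In particular, each ball $B(u,2h)$ is an isometrically embedded tree.

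**Step 1: most rows split into well-separated bunches.** Let $Z_u$ be the support of row $u$ of $E$. Call $u$ *bad* if two vertices of $Z_u$ have distance in $(R,h]$. If $u$ is not bad, $Z_u$ splits into *bunches* of diameter at most $R$, at mutual distances greater than $h$.

Consider a pair $(u,v)$ with $(E^2)_{uv}>0$ and $R<d(u,v)\le h$. There are $q^h$ vertices $u'$ at distance $h$ from $u$ whose path from $u$ does not start towards $v$. Since $E^2$ commutes with $G_h(A)$, for each such $u'$ we can choose $v'$ with
$$(E^2)_{u'v'}>0,\qquad d(v,v')=h.$$
Each $v'$ is chosen at most $K^2$ times. At most $q^{h-R}\le q^h/(2K^2)$ vertices $v'$ have $u$ on their path from $v$. So for at least $q^h/2$ choices of $u'$, that path avoids $u$.

For these choices, the geodesic from $u'$ to $v'$ passes through $u$ after exactly $h$ steps. Thus $(u',v')$ determines $u$, and leaves at most $K^2$ possibilities for $v$. There are at most $nK^2$ pairs $(u',v')$, and hence at most $2K^4nq^{-h}$ pairs $(u,v)$. Each pair lies in at most $K$ sets $Z_w$. So there are at most $2K^5nq^{-h}$ bad vertices.

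**Step 2: bunches are radial.** A *profile* is a polynomial $P=\sum_{j\le R}\gamma_jG_j$ with nonnegative integers $\gamma_j$. Say that $u$ and $v$ are *linked by $P$* if neither is bad and both of the following hold:

* row $v$ of $P(A)$ is the restriction of row $u$ of $E$ to one bunch, extended by zero;
* the same is true with $u$ and $v$ exchanged.

*Claim. Suppose that $E_{u_0v_0}>0$ and that $B=B(u_0,4\ell)$ and $B'=B(v_0,4\ell)$ contain no bad vertex. Then there are a profile $P$ and an isomorphism $\sigma$ from $B(u_0,2\ell)$ onto a ball, such that $u$ and $\sigma u$ are linked by $P$ for all $u\in B(u_0,2\ell)$. For $u=u_0$, the bunch concerned is the one containing $v_0$.*

Let $u\in B$ and $j=d(u,u_0)$. Commutation with $G_j(A)$ gives a vertex of $Z_u$ at distance $j$ from $v_0$. Its bunch $Y_u$ lies in $B(v_0,j+R)$ and equals $Z_u\cap B(v_0,h/2)$. Similarly, $Y'_v=Z_v\cap B(u_0,h/2)$ is a bunch for each $v\in B'$.

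For $u\in B$ and $v\in B'$, compare the $(u,v)$ entries of $EG_j(A)=G_j(A)E$ for $j\le9\ell$. This shows that the set of distances from $v$ to $Y_u$ equals the set of distances from $u$ to $Y'_v$.

A finite vertex set in a tree has a centre, which is a vertex or the midpoint of an edge. The greatest distance from a point to the set equals its distance to the centre plus the radius. Let $\sigma u$ and $r_u$ be the centre and radius of $Y_u$, and let $\sigma'v$ and $r'_v$ be those of $Y'_v$. We obtain
$$d(v,\sigma u)+r_u=d(u,\sigma'v)+r'_v\qquad(u\in B,\ v\in B').\tag{8}$$

Fix distinct $u_1,u_2\in B(u_0,3\ell+2R)$. By (8), the two functions
$$d(v,\sigma u_1)-d(v,\sigma u_2)\qquad\text{and}\qquad d(u_1,\sigma'v)-d(u_2,\sigma'v)$$
of $v\in B'$ differ by the constant $r_{u_1}-r_{u_2}$. The extreme values of the first are $\pm d(\sigma u_1,\sigma u_2)$.

The extreme values of the second are $\pm d(u_1,u_2)$. To attain the maximum, extend the path from $u_1$ to $u_2$ by $R$ steps to a vertex $u_3$, and take $v\in Y_{u_3}$. Then $u_3\in Y'_v$, so $\sigma'v$ is within $R$ of $u_3$. The path from $u_1$ to $\sigma'v$ thus passes through $u_2$. The minimum is symmetric.

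Comparing extreme values shows that $r_u$ is a constant $r$ and that $\sigma$ preserves distances on $B(u_0,3\ell+2R)$. Since $k\ge3$, the point $\sigma u_0$ is a branch point, and hence a vertex. So all these $\sigma u$ are vertices, and by regularity $\sigma$ maps balls onto balls. The same holds for $\sigma'$, with a constant radius $r'$.

For $u\in B(u_0,3\ell)$, putting $v=\sigma u$ in (8) gives $r=d(u,\sigma'\sigma u)+r'$. By symmetry $r=r'$, and so $\sigma'\sigma u=u$.

Now put $\Psi(u,w)=E_{u,\sigma w}$ for $u,w\in B(u_0,3\ell)$. This vanishes when $d(u,w)>r$. Away from the boundary of the ball, it satisfies
$$\sum_{u'\sim u}\Psi(u',w)=\sum_{w'\sim w}\Psi(u,w').\tag{9}$$
Suppose a solution of (9) vanishes at distances greater than $j$. For a path $z_0\dots z_{j+1}$, equation (9) at $(z_0,z_{j+1})$ reads
$$\Psi(z_1,z_{j+1})=\Psi(z_0,z_j).$$
So the value on a directed path of length $j$ is unchanged when the path slides one step. If $j=0$, the value is therefore constant. If $j\ge1$, sliding backwards shows that it depends only on the first directed edge. Sliding forwards then shows that the edges $z_0z_1$ and $z_1z_2$ have equal values whenever $z_0\ne z_2$. As $k\ge3$, all edges entering or leaving a vertex have the same value.

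Thus $\Psi$ is a constant $\gamma_j$ on pairs at distance $j$, after the radius of the ball is reduced by $O(j+1)$. Subtract $\gamma_jG_j(A)$, which also satisfies (9), and repeat with $j-1$. The total loss of radius is $O(R^2)=o(\ell)$. We conclude that
$$E_{u,\sigma w}=\gamma_{d(u,w)}\qquad\text{for }u,w\in B(u_0,2\ell+R),$$
where $\gamma_j=0$ for $j>r$. Since $Y_u\subseteq B(\sigma u,r)$ and $Y'_{\sigma u}\subseteq B(u,r)$, this proves the claim.

**Step 3: definition of $H$.** Put $H_{uv}=P$ if $u$ and $v$ are linked by $P$, and $H_{uv}=0$ if they are not linked. This is well defined: $v$ is the centre of the bunch concerned, distinct bunches have distinct centres, and the entries on the bunch determine $P$.

The matrix $H$ is symmetric, and its diagonal is zero by Lemma 1. Moreover $\sum_vH_{uv}(k)\le K$. Hence each row has at most $K$ nonzero entries, all of degree at most $\delta=\lfloor\log_2K\rfloor$. Since $|G_j|\le G_j(k)$ on $I$, properties 1 and 2 follow.

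**Step 4: traces.** Call $u$ *deep* if no bad vertex is within $10\ell$ steps of $u$ in the graph defined by $A+E$. By Step 1, the proportion of vertices that are not deep is at most $2K^5q^{-h}(k+K)^{10\ell+1}$, which is negligible.

Linked vertices are within $R+1$ steps in that graph. So the claim applies to every bunch of every vertex reached from a deep vertex by at most $S$ links. Write $\mathbf e_u$ for a standard basis row vector. At each vertex $u$ so reached, we have $\mathbf e_uE=\sum_v\mathbf e_vH_{uv}(A)$. Since $E$ commutes with $A$, induction gives
$$\mathbf e_uE^s=\sum_v\mathbf e_v\,(H^s)_{uv}(A)\qquad(u\text{ deep},\ s\le S).\tag{10}$$

Let $j\le\ell$. Multiply (10) by $G_j(A)$ and take the $u$th coordinate. All polynomials involved have degree at most $2\ell$. The term $v=u$ therefore contributes $\int(H^s)_{uu}G_j\,d\kappa$. The other terms vanish unless there is a vertex $v$ with
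$$(H^s)_{uv}\ne0,\qquad0<d(u,v)\le2\ell.\tag{11}$$

Nonzero entries of $H$ are positive at $x=k$, so $(H^s)_{uv}\ne0$ exactly when a chain of $s$ links joins $u$ to $v$. Suppose a deep vertex $u$ satisfies (11). Composing the isomorphisms from the claim gives an isomorphism $\sigma:B(u,\ell)\to B(v,\ell)$ with $(H^s)_{w,\sigma w}\ne0$ for all $w\in B(u,\ell)$.

For at least $(k-2)q^{\ell-1}\ge q^\ell/2$ vertices $w$ at distance $\ell$ from $u$, the walk $w\dots u\dots v\dots\sigma w$ is non-backtracking. Indeed, only two first steps from $u$ need to be avoided. Each such pair $(w,\sigma w)$ determines $u$. As $H^s$ has at most $nK^s$ nonzero entries, the proportion of deep vertices satisfying (11) is $O(K^sq^{-\ell})$. This is negligible, because $\ell\log q\ge c\sqrt L$.

So $(E^sG_j(A))_{uu}=\int(H^s)_{uu}G_j\,d\kappa$ for all but a negligible proportion of the vertices $u$. Both sides are always $O(K^sq^{j/2})$. This proves property 3 for $j\le\ell$.

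For $j>\ell$, the integral in property 3 vanishes because $\delta s\le\ell$. The remaining term is negligible by (7). ∎

## 6. Comparing two multiplicities

By Rellich's theorem [15, Chapter II, §6], the eigenvalues of the real symmetric matrix $H(x)$ can be listed as real-analytic functions of $x\in\mathbb R$. Let $y_1,y_2,\dots$ be the distinct functions in this list. Let $y_j$ occur $n\beta_j$ times, where
$$\beta_1\ge\beta_2\ge\cdots,\qquad\sum_j\beta_j=1.$$
On $I$ we have $|y_j|\le K$. Markov's inequality gives $|y_j'|\le\|H'\|\le\delta^2K$, so each $y_j$ varies negligibly on a cluster. By (2), there is a unique point $\theta_{ij}\in I_i$ with
$$\lambda(\theta_{ij})=y_j(\theta_{ij}).$$
For $\theta\in I_i$, define
$$p(\theta)=\frac{a(\theta)}{w_i},\qquad b(\theta)=\frac1n\dim\ker\big(H(\theta)-\lambda(\theta)\big)=\sum_{j:\,\theta_{ij}=\theta}\beta_j.$$
Both are finitely supported probability distributions on each cluster. The function $b$ is invariant on $\Theta$, because field isomorphisms preserve rank.

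**Moments.** Expand $\Lambda_i$ in the basis $G_0,\dots,G_{m+1}$. By orthogonality, the coefficient of $G_j$ has absolute value at most $m^{O(1)}q^{-j/2}$. So for $s\le S$, Proposition 4 shows that $\tau(E^s\Lambda_i(A))$ differs negligibly from
$$\int\Lambda_i(x)\,\tau\big(H(x)^s\big)\,d\kappa=\omega_i\,\tau\big(H(t_i)^s\big).$$
This equality follows from (1), since $\delta s<m$ and $F$ is orthogonal, for the semicircle measure, to all polynomials of degree at most $m-2$. Using (3), the three quantities
$$\sum_{\theta\in I_i}p(\theta)\lambda(\theta)^s,\qquad\tau\big(H(t_i)^s\big),\qquad\sum_{\theta\in I_i}b(\theta)\lambda(\theta)^s\tag{12}$$
therefore differ negligibly.

By Jackson's theorem, a function $\psi:[-K,K]\to[0,1]$ with Lipschitz constant at most $2/\rho$ is uniformly within $O(K/(\rho S))=O(K\rho)$ of a polynomial of degree at most $S$. This polynomial is bounded on $[-1,1]$, so its coefficients are at most $\exp(O(S))$ in absolute value. Consequently, uniformly in $i$ and in such $\psi$,
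$$\sum_{\theta\in I_i}\big(p(\theta)-b(\theta)\big)\psi(\lambda(\theta))\quad\text{is small.}\tag{13}$$

**There is more than one eigenvalue function.** We claim that
$$1-\beta_1\ge1/(4K^2).\tag{14}$$
We may assume $\beta_1\ge1/2$. Since $\tau(H)=0$, we have $|y_1|\le2(1-\beta_1)K$ on $I$. Hence $\tau(H^2)\le3(1-\beta_1)K^2$ there. On the other hand, (12) gives
$$\sum_iw_i\,\tau\big(H(t_i)^2\big)=\tau(E^2)+o(1)\ge1-o(1).$$
This proves (14).

**Crossings are rare.** Put
$$z(x)=\sum_{j\ne l:\ y_j(x)=y_l(x)}\beta_j\beta_l.$$
Up to sign, the product $\prod_{j\ne l}(y_j-y_l)^{n^2\beta_j\beta_l}$ is the last nonzero coefficient of the characteristic polynomial of $H\otimes1-1\otimes H$. It is therefore a nonzero polynomial of degree at most $\delta n^2$. It vanishes at $x$ to order at least $n^2z(x)$, so $\sum_xz(x)\le\delta$. Since $\delta/m$ is small, (3) gives
$$\sum_\theta a(\theta)z(\theta)\ \text{ is small},\qquad\max_{I_i}z\ \text{ is small for almost all }i.\tag{15}$$

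We now pass from test functions to individual eigenvalues. We need to do this in two settings, the second of which removes a possibly dominant function $y_1$.

* **Setting I.** Let $\mathcal J$ be the set of all indices $j$, let $T=\bigcup_iI_i$, and let $\mu=1$.
* **Setting II.** Assume that $y_1\in\mathbb Z[x]$ and $\beta_1\ge c$. Let $\mathcal J=\{j:j\ge2\}$, let $T=\{\theta\in\bigcup_iI_i:\lambda(\theta)\ne y_1(\theta)\}$, and let $\mu=1-\beta_1$.

**Proposition 5.** *In either setting:*

1. *$\max_{T\cap I_i}|p-b|=o(\mu)$, uniformly for almost all $i$;*
2. *$\max_{j\in\mathcal J}\beta_j\ge c\mu$.*

*Proof.* By (14), every small quantity is $o(\mu^2)$. The set $\Theta\cap T$ is invariant. Also
$$\prod_{j\in\mathcal J}\big(y-y_j(x)\big)^{n\beta_j}$$
belongs to $\mathbb Z[x,y]$ and is monic in $y$. So each weighted family used below is an invariant multiset of algebraic integers, once denominators are cleared from the weights. Its members have absolute value at most $2K$, and Lemma 3 applies.

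We first introduce a cutoff. In Setting I, put $\chi=1$. In Setting II, for $\theta\in I_i$, let $\chi(\theta)$ be $0$ if $|\lambda(\theta)-y_1(t_i)|\le\rho$ and $1$ if this distance is at least $2\rho$. In between, let it be linear in the distance. Thus $\chi$ vanishes outside $T$.

Put $\mu'=\sum_{\theta\in T}a(\theta)$. We claim that
$$\sum_{\theta\in T}a(\theta)\big(1-\chi(\theta)\big)=o(\mu'),\qquad\sum_iw_i\sum_{j\in\mathcal J}\beta_j\big(1-\chi(\theta_{ij})\big)=o(\mu).\tag{16}$$
Only Setting II needs proof. The first estimate is Lemma 3 for the numbers $\lambda(\theta)-y_1(\theta)$, with weights $a(\theta)$.

For the second, note that $\chi(\theta_{ij})<1$ implies $|y_j-y_1|\le3\rho$ throughout $I_i$. Apply Lemma 3 to the numbers $y_j(\theta)-y_1(\theta)$, where $\theta\in\Theta$ and $j\in\mathcal J$, with weights $a(\theta)\beta_j$. The zero members have total weight at most $\sum_\theta a(\theta)z(\theta)/\beta_1$, which is small by (15). This proves (16).

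By (13), the sums $\sum_{I_i}p\chi$ and $\sum_{j\in\mathcal J}\beta_j\chi(\theta_{ij})$ differ by a small quantity. With (16), this gives
$$\sum_iw_i\Big|\sum_{T\cap I_i}p-\mu\Big|=o(\mu+\mu').$$
It follows that
$$\mu'=(1+o(1))\mu,\qquad\sum_{T\cap I_i}p=(1+o(1))\mu\ \text{ for almost all }i.\tag{17}$$

Now let $\Phi(y)=\max(0,1-|y|/\rho)$. Applying (13) for each fixed $\theta'$ shows that
$$D_i=\sum_{\theta,\theta'\in I_i}(p-b)(\theta)\,(p-b)(\theta')\,\chi(\theta)\chi(\theta')\,\Phi\big(\lambda(\theta)-\lambda(\theta')\big)$$
is small. Separate the diagonal terms, and discard the nonnegative off-diagonal products $p(\theta)p(\theta')$ and $b(\theta)b(\theta')$. This gives
$$\sum_{I_i}\chi^2(p-b)^2\le D_i+2\sum_{\substack{\theta,\theta'\in T\cap I_i,\ \theta\ne\theta'\\|\lambda(\theta)-\lambda(\theta')|<\rho}}p(\theta)b(\theta').$$
If $\theta'=\theta_{ij}$ in the last sum, then $j\in\mathcal J$. Moreover $0<|\lambda(\theta)-y_j(\theta)|\le2\rho$, where the strict inequality comes from the uniqueness of $\theta_{ij}$.

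Apply Lemma 3 to the numbers $\lambda(\theta)-y_j(\theta)$, where $\theta\in\Theta\cap T$ and $j\in\mathcal J$, with weights $a(\theta)\beta_j$. Their total weight is $\mu'\mu$. We obtain
$$\sum_iw_i\sum_{I_i}\chi^2(p-b)^2=o(\mu^2).$$
So $\chi|p-b|=o(\mu)$ on $I_i$ for almost all $i$. By (16), also $(1-\chi)(p+b)=o(\mu)$ on $T\cap I_i$ for almost all $i$. This proves assertion 1.

Suppose that assertion 2 fails, so that $\max_{\mathcal J}\beta_j=o(\mu)$ along a subsequence. For $\theta\in T$,
$$b(\theta)^2\le\mu\max_{\mathcal J}\beta_j+z(\theta).$$
By (15) and assertion 1, we then have $\max_{T\cap I_i}p=o(\mu)$ for almost all $i$.

Apply Lemma 2 to $\alpha=a\mathbf 1_T$. By (17), (3) and (6), its left side is at least $(1+c-o(1))\mu^2/m$. Since $\sum\alpha^2\le C/m$, its right side is $(1+o(1))\mu^2/m$. This is a contradiction. ∎

## 7. Proof of the theorem

Setting I gives $\beta_1\ge c$. If $\beta_1=\beta_2$, take $T$ and $\mu$ from Setting I.

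If $\beta_1>\beta_2$, consider the squarefree decomposition of $\det(y-H(x))$ over $\mathbb Q(x)$. The factor with the largest exponent is linear in $y$, and its root is $y_1$. By Gauss's lemma, $y_1\in\mathbb Z[x]$. In this case take $T$ and $\mu$ from Setting II.

Either way, $\beta_2\ge c\mu$. Define the invariant set
$$X=\{\theta\in\Theta:b(\theta)\ge\beta_1\}\cup\{\theta\in\Theta\cap T:b(\theta)\ge\beta_2\}.$$
For every $i$ we have
$$|X\cap I_i|\le1/\beta_1+\mu/\beta_2\le C_0,$$
where $C_0$ is a constant.

By (14) and (15), for almost all $i$ we have $z<\beta_1\beta_2$ on $I_i$. Then $\theta_{i1}\ne\theta_{i2}$, and so $\theta_{i2}\in T$. By Proposition 5, for almost all $i$ we have $p=(1+o(1))b$ at these two points and throughout $X\cap I_i$. In particular, both points are eigenvalues and belong to $X$.

The function $Q=ma/b$ on $X$ is invariant. We have shown that, for almost all $i$,
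$$|X\cap I_i|\ge2,\qquad Q=mw_i+o(1)\ \text{ on }X\cap I_i.\tag{18}$$

**Case 1: $m\to\infty$.** Fix $\eta>0$ and partition $X$ into the invariant sets
$$X_j=\{\theta\in X:j\eta\le Q(\theta)<(j+1)\eta\}.$$
Let $\gamma(\eta)$ be the supremum, over real $y$, of the proportion of $[0,\pi]$ on which $|f-y|\le2\eta$. Since $f$ is continuous and strictly monotone on each half of $[0,\pi]$, we have $\gamma(\eta)\to0$ as $\eta\to0$.

By (5) and (18), uniformly in $j$,
$$|X_j|\le\big(C_0\gamma(\eta)+o(1)\big)m.$$
The function $f$ takes values in $\eta\mathbb Z$ at only finitely many points. So for almost all $i$, the set $X\cap I_i$ lies in a single $X_j$.

Apply Lemma 2 to the indicator of each $X_j$ and sum over $j$. Since $|X|\le C_0m$, we get
$$(2-o(1))m\le\frac{1+o(1)}m\sum_j|X_j|^2+o(m)\le\big(C_0^2\gamma(\eta)+o(1)\big)m.$$
This is false when $\eta$ is sufficiently close to zero.

**Case 2: $m$ is constant.** Now $q\to\infty$, and (18) holds for every $i$. Take $i=\lceil m/2\rceil$. By (4), only the indices $i$ and $m+1-i$ have the same limiting weight as $i$. Since $Q$ is invariant, so is the set
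$$Y=X\cap(I_i\cup I_{m+1-i}).$$
Let $\nu$ be the proportion of ordered pairs of distinct elements of $Y$ that lie in a common cluster. If $m$ is odd, then $\nu=1$. If $m$ is even, then $m\ge4$ and $|Y|\ge4$, so
$$\nu\ge\frac{|Y|-2}{2(|Y|-1)}\ge\frac13.$$
In both cases $\nu m\ge4/3$. The geometric mean of $|\theta-\theta'|$ over all ordered pairs of distinct elements of $Y$ is therefore at most
$$(4\sqrt q)^{1-\nu}(2\Delta)^\nu=q^{(1-\nu m)/2+o(1)}\to0.$$
But the product of these differences is a nonzero integer, a contradiction.

Both cases are impossible. So the sequence chosen in Section 2 does not exist, and the theorem follows. ∎
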